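# The classification of compact geodesic orbit spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all geodesic orbit metrics, Riemannian and sub-Riemannian, on all homogeneous spaces $G/H$ of compact Lie groups. No assumption is made on $G$, on $H$ or on the isotropy representation. Every geodesic orbit Hamiltonian is built from $\operatorname{Ad}(G)$-invariant forms and from explicit terms attached to nine types of simple ideals of the isotropy algebra. As a consequence, every left-invariant geodesic orbit metric on a compact simple Lie group is naturally reductive.

## 1. Introduction

### 1.1. Previous results

An invariant Riemannian metric on $G/H$ is *geodesic orbit* (GO) if every geodesic is an orbit of a one-parameter subgroup of $G$. An invariant sub-Riemannian structure is GO if this holds for every normal extremal in $T^*(G/H)$.

The classification problem goes back to Kowalski and Vanhecke [KV], who solved it in dimensions at most six. For compact spaces it has been solved in the following cases, among others:

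- certain fibrations over irreducible symmetric spaces (Tamaru [T]);
- positive Euler characteristic (Alekseevsky–Nikonorov [AN]);
- Ledger–Obata spaces (Nikolayevsky–Nikonorov [NN]);
- abelian isotropy (Souris [S1]);
- simple isotropy (Chen–Nikolayevsky–Nikonorov [CNN]).

An, Yan, Zhang and Zhang [AYZZ] extended the last result to sub-Riemannian structures. To our knowledge the strongest result so far is the recent preprint of Chen, Chen, Yan and Zhu [CCYZ], which treats Riemannian metrics when $G$ is simple.

We solve the problem for every compact $G$.

### 1.2. Notation

Let $G$ be compact and connected and let $H$ be a closed subgroup. Every compact Riemannian GO manifold has this form, since its isometry group is compact. A structure on $G/H$ is GO exactly when its lift to $G/H^\circ$ is, so we assume that $H$ is connected.

Write $\mathfrak g=\mathfrak g_0\oplus\mathfrak g_1\oplus\dots\oplus\mathfrak g_n$, where $\mathfrak g_0$ is the centre and the other ideals are simple. Fix an invariant inner product that equals the negative Killing form on each simple ideal. Write $p_i=\pi_i(p)$ for the component of $p$ in $\mathfrak g_i$, and $p_U$ for its orthogonal projection to a subspace $U$. The symbol $\ominus$ denotes a relative orthogonal complement.

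Identify the cotangent space at the origin with $\mathfrak m=\mathfrak h^\perp$. An invariant structure is given by its cometric, an $H$-invariant quadratic form $q(p)=\langle Ap,p\rangle$ on $\mathfrak m$ with $A$ symmetric. It is Riemannian if $A>0$, and the metric is then $\langle A^{-1}\cdot,\cdot\rangle$. It is sub-Riemannian if $A\ge0$ and $\Delta=\operatorname{im}A$ is *bracket generating*, meaning that $\mathfrak h+\Delta$ generates $\mathfrak g$.

In both cases the geodesic lemma ([KV], [AYZZ, Lemmas 2.2 and 3.1]) says that the structure is GO if and only if

$$\text{for every }p\in\mathfrak m\text{ there is }Z\in\mathfrak h\text{ with }[p,Ap+Z]=0.\tag{1}$$

We call any quadratic form satisfying (1) a *GO form*. GO forms make up a vector space. They are automatically $H$-invariant, because (1) gives $[p,Ap]\perp\mathfrak h$.

### 1.3. Results

A **block** of $(\mathfrak g,\mathfrak h)$ is a simple ideal $\mathfrak s$ of $\mathfrak h$ that lies in a single $\mathfrak g_i$, with $(\mathfrak g_i,\mathfrak s)$ isomorphic to a pair in Table 1.

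In rows 1–4 the centralizer of $\mathfrak s$ in $\mathfrak g_i$ has a one-dimensional centre $\mathbb R\zeta_{\mathfrak s}$. For these rows put $\ell_{\mathfrak s}(p)=\langle p,\zeta_{\mathfrak s}\rangle$.

**Table 1.** All embeddings are the standard ones, and $\mathfrak{spin}(7)\subset\mathfrak{so}(8)$ is the spin embedding.

| | $\mathfrak g_i$ | $\mathfrak s$ | range | linear form | quadratic form $e_{\mathfrak s}$ |
|---|---|---|---|---|---|
| 1 | $\mathfrak{su}(k+r)$ | $\mathfrak{su}(k)$ | $1\le r<k$ | $\ell_{\mathfrak s}$ | none |
| 2 | $\mathfrak{so}(4k+2)$ | $\mathfrak{su}(2k+1)$ | $k\ge2$ | $\ell_{\mathfrak s}$ | none |
| 3 | $\mathfrak e_6$ | $\mathfrak{so}(10)$ | | $\ell_{\mathfrak s}$ | none |
| 4 | $\mathfrak{su}(2k+1)$ | $\mathfrak{sp}(k)$ | $k\ge2$ | $\ell_{\mathfrak s}$ | $\lVert p_{\mathfrak{su}(2k)\ominus\mathfrak s}\rVert^2$ |
| 5 | $\mathfrak{sp}(k+1)$ | $\mathfrak{sp}(k)$ | $k\ge1$ | none | $\lVert p_{\mathfrak{sp}(1)}\rVert^2$, where $\mathfrak{sp}(1)$ centralizes $\mathfrak s$ |
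| 6 | $\mathfrak{so}(2k+1)$ | $\mathfrak{su}(k)$ | $k\ge3$ | none | $\lVert p_{\mathfrak{so}(2k)\ominus\mathfrak u(k)}\rVert^2+\frac{2\lfloor k/2\rfloor}{k}\lVert p_{\mathfrak u(k)\ominus\mathfrak s}\rVert^2$ |
| 7 | $\mathfrak{so}(8+r)$ | $\mathfrak{spin}(7)$ | $r=1,2,3$ | none | $\lVert p_{\mathfrak{so}(8)\ominus\mathfrak s}\rVert^2$ |
| 8 | $\mathfrak{so}(9)$ | $\mathsf G_2$ | | none | $\lVert p_{\mathfrak{so}(7)\ominus\mathfrak s}\rVert^2$ |
| 9 | $\mathfrak{so}(8)$ | $\mathsf G_2$ | | none | any $\mathfrak s$-invariant form in $p_{\mathfrak{so}(8)\ominus\mathfrak s}\in\mathbb R^7\oplus\mathbb R^7$ |

Here $\mathsf G_2$ denotes the compact exceptional Lie algebra of dimension 14.

**Theorem A.** *A quadratic form on $\mathfrak m$ is a GO form if and only if it can be written as*

$$q(p)=\sum_{i=1}^n c_i\lVert p_i\rVert^2+\sum_{\mathfrak s}a_{\mathfrak s}\,e_{\mathfrak s}(p)+\varphi\big(p_0,\ell_{\mathfrak s_1}(p),\dots,\ell_{\mathfrak s_d}(p)\big).\tag{2}$$

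*Here $c_i,a_{\mathfrak s}\in\mathbb R$, and the second sum runs over the blocks in rows 4–9. The blocks in rows 1–4 are $\mathfrak s_1,\dots,\mathfrak s_d$, and $\varphi$ is an arbitrary quadratic form on $\mathfrak g_0\oplus\mathbb R^d$.*

*In particular, the Riemannian GO metrics on $G/H$ are exactly the duals of the forms (2) that are positive definite on $\mathfrak m$.*

**Theorem B.** *The sub-Riemannian GO structures on $G/H$ are exactly the forms (2) that are nonnegative on $\mathfrak m$ and satisfy the following conditions.*

- *(a) If $i\ge1$ and $\pi_i(\mathfrak h)\ne\mathfrak g_i$, then $c_i>0$. If $\mathfrak g_i$ contains a block $\mathfrak s$ of row 9, the condition is instead that $q$ is not identically zero on $\mathfrak g_i\ominus\mathfrak u$ for any $\mathfrak u\cong\mathfrak{so}(7)$ with $\mathfrak s\subset\mathfrak u\subset\mathfrak g_i$.*
- *(b) If a simple ideal of $\mathfrak h$ projects onto two distinct simple ideals $\mathfrak g_i$ and $\mathfrak g_j$, then $c_i+c_j>0$.*
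- *(c) The form $q$ is positive definite on $\mathfrak m\cap\mathfrak g_0$.*

**Corollary C.**

1. *If there is no block, every Riemannian GO metric on $G/H$ is naturally reductive with respect to $G$.*
2. *If there is no block in rows 4–9, every such metric is naturally reductive with respect to $G\times T$ for a torus $T$.*
3. *A left-invariant metric on a compact connected simple Lie group is GO with respect to its isometry group if and only if it is naturally reductive.*

The metrics in part 3 are therefore those classified by D'Atri and Ziller [DZ]. Part 3 was known for metrics arising from flag manifolds [CCW] and for the group $G_2$ [S2].

The spaces in Theorem A need not be products of spaces of simple groups. For example, let $G=\prod_{i=1}^n\mathrm{Sp}(k_i+1)$ and $H=\prod_i\mathrm{Sp}(k_i)\times\operatorname{diag}\mathrm{Sp}(1)$, with $n\ge3$ and all $k_i\geq 1$. The invariant metrics depend on $n(n+1)/2$ parameters, and the GO metrics on exactly $2n$.

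### 1.4. Method

GO forms are the quadratic elements of an algebra that Knop identified with the invariants of a finite reflection group (§2). Decomposing that group into irreducible factors reduces the problem to the pairs $(\mathfrak g_i,\mathfrak h\cap\mathfrak g_i)$ (§3). This reduction is the main new step.

For simple $G$, the statement of Theorem A is due to [CCYZ]. In §§4–5 we give a short proof that does not rely on that preprint. From [CNN] we use only the existence of the metrics in Table 1. The other outside results are stated where they are used.

## 2. GO forms and invariant theory

Let $R\subset\mathbb C[\mathfrak m_{\mathbb C}]$ consist of the restrictions of the $G$-invariant polynomials on $\mathfrak g_{\mathbb C}$. Let $S=S(\mathfrak g,\mathfrak h)$ be the integral closure of $R$ in $\mathbb C[\mathfrak m_{\mathbb C}]$. It is graded and stable under complex conjugation.

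Since $H$ is connected, the elements of $S$ are $H$-invariant. They are thus invariant functions on $T^*(G_{\mathbb C}/H_{\mathbb C})$, and the following theorem applies.

**Knop's theorem** ([Kn]; see also the introduction of [L2]). *There are a subspace $\mathfrak a$ of a Cartan subalgebra of $\mathfrak g_{\mathbb C}$, a finite group $W\subset N_{G_{\mathbb C}}(\mathfrak a)/Z_{G_{\mathbb C}}(\mathfrak a)$ generated by reflections, and an algebra isomorphism*

$$\gamma:S\to\mathbb C[\mathfrak a]^W$$

*such that $\gamma(F|_{\mathfrak m_{\mathbb C}})=F|_{\mathfrak a}$ for every invariant polynomial $F$ on $\mathfrak g_{\mathbb C}$. The morphism $\mathfrak m_{\mathbb C}\to\operatorname{Spec}S$ is surjective.*

In particular, $S$ is a polynomial ring. The next statement builds on Jovanović's observation that GO Hamiltonians are Poisson central among invariant functions [J, Lemma 2].

**Proposition 1.** *The GO forms are exactly the real quadratic forms in $S$.*

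*Proof.* Let $F=(F_1,\dots,F_l)$ be generators of $\mathbb R[\mathfrak g]^G$. They separate adjoint orbits.

Let $q$ be a GO form, and let $p$ lie in the open set where $F|_{\mathfrak m}$ has maximal rank. Every $\xi\in\ker d(F|_{\mathfrak m})_p$ is tangent to a curve in $\operatorname{Ad}(G)p\cap\mathfrak m$. So $\xi=[Y,p]$ for some $Y\in\mathfrak g$. By (1),

$$\tfrac12\,dq_p(\xi)=\langle Ap,\xi\rangle=\langle Ap+Z,[Y,p]\rangle=0.$$

By the Jacobian criterion, $q$ is algebraic over $R$. Hence $q=u/v$ with $u,v$ coprime in the polynomial ring $S$. If $v$ were not constant, some point of $\operatorname{Spec}S$ would have $v=0$ and $u\ne0$. A preimage of this point in $\mathfrak m_{\mathbb C}$ would contradict $u=qv$. Thus $q\in S$.

Conversely, let $q\in S$ be real and quadratic. Differentiating an equation of minimal degree for $q$ over $R$ shows that $dq_p$ is a combination of the $d(F_j|_{\mathfrak m})_p$ for generic $p\in\mathfrak m$. The gradients $\nabla F_j(p)\in\mathfrak g$ commute with $p$, so (1) holds for generic $p$.

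The polynomial vector field $p\mapsto[p,Ap]$ therefore takes values in $\mathfrak m$ and annihilates all $H$-invariant polynomials. These separate $H$-orbits, so its flow preserves every orbit. Hence $[p,Ap]\in[\mathfrak h,p]$ for all $p$. ∎

**Lemma 2.** *Every form (2) is a GO form.*

*Proof.* For each pair $(\mathfrak g_i,\mathfrak s)$ of Table 1, the listed forms $e_{\mathfrak s}$ and $\ell_{\mathfrak s}^2$ are GO forms on $\mathfrak g_i\ominus\mathfrak s$. Indeed, adding a small multiple of one of them to $\lVert p\rVert^2$ gives the cometric of a GO metric in [CNN, Table 1].

By Proposition 1, $e_{\mathfrak s}$ and $\ell_{\mathfrak s}$ satisfy monic equations on $\mathfrak g_i\ominus\mathfrak s$ whose coefficients are invariants of $\mathfrak g_i$. For a block $\mathfrak s$ we have $\pi_i(\mathfrak m)\subset\mathfrak g_i\ominus\mathfrak s$, so these equations pull back to $\mathfrak m$. Thus $e_{\mathfrak s},\ell_{\mathfrak s}\in S$.

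The functions $\lVert p_i\rVert^2$ and the coordinates of $p_0$ lie in $R$. Now apply Proposition 1. ∎

We also need a standard fact.

**Lemma 3.** *Suppose that $q>0$ and that (1) holds with $Z=Z(p)$ linear and $H$-equivariant. Then the metric is naturally reductive. If $\mathfrak g$ is simple, $q$ is a multiple of $\lVert p\rVert^2$.*

*Proof.* The vectors $X=Ap+Z(p)$ form an invariant complement $\mathfrak m'$ to $\mathfrak h$. The metric pairs $X$ with the class of $Y\in\mathfrak g$ to give $\langle p,Y\rangle$. The identity $\langle p,[X,Y]\rangle=\langle[p,X],Y\rangle=0$ is natural reductivity.

If $\mathfrak g$ is simple and $\mathfrak m'\neq0$, the ideal $\mathfrak m'+[\mathfrak m',\mathfrak m']$ equals $\mathfrak g$. By Kostant's theorem [Ko], the metric then extends to an invariant nondegenerate form on $\mathfrak g$ for which $\mathfrak m'\perp\mathfrak h$. This form is a multiple of the Killing form. ∎

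## 3. Reduction to simple groups

Put $\mathfrak h_i=\mathfrak h\cap\mathfrak g_i$. A vector of $\mathfrak g_i$ is orthogonal to $\pi_i(\mathfrak m)$ exactly when it lies in $\mathfrak h$. So $\pi_i$ maps $\mathfrak m$ onto $\mathfrak g_i\ominus\mathfrak h_i$.

**Theorem 4.** *The algebra $S(\mathfrak g,\mathfrak h)$ is generated by the subalgebras $\pi_i^*S(\mathfrak g_i,\mathfrak h_i)$, $0\le i\le n$.*

*Proof.* These subalgebras are integral over $R$, so they lie in $S$.

Let $\mathfrak t=\bigoplus\mathfrak t_i$ be a Cartan subalgebra of $\mathfrak g_{\mathbb C}$ containing $\mathfrak a$. Let $E_i\subset\mathfrak a^*$ be the space of linear forms that factor through $\pi_i:\mathfrak a\to\mathfrak t_i$. Then $\mathfrak a^*=\sum E_i$. The group $W$ acts by inner automorphisms, which commute with $\pi_i$. So each $E_i$ is a $W$-submodule.

Since $W$ is generated by reflections, we have

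$$W=W_1\times\dots\times W_m,\qquad \mathfrak a^*=V_0\oplus V_1\oplus\dots\oplus V_m.$$

Here $W$ fixes $V_0$, and $W_j$ acts irreducibly and nontrivially on $V_j$ and trivially on the other summands.

For $j\ge1$, the module $V_j$ occurs in $\mathfrak a^*$ with multiplicity one. It occurs in some $E_i$, and hence it is contained in that $E_i$. Also $V_0=\sum E_i^W$. Since

$$\mathbb C[\mathfrak a]^W=\operatorname{Sym}(V_0)\otimes\bigotimes_{j\ge1}\operatorname{Sym}(V_j)^{W_j},$$

this algebra is generated by its subalgebras $\operatorname{Sym}(E_i)^W$.

Let $P\in\operatorname{Sym}(E_i)^W$ and $f=\gamma^{-1}(P)$. The polynomial $P$ is pulled back from $\mathfrak t_i$. By Chevalley's restriction theorem it satisfies a monic equation whose coefficients are restrictions of invariants $F_1,\dots,F_l$ of $\mathfrak g_i$. Applying $\gamma^{-1}$ gives

$$f^l+(F_1\circ\pi_i)f^{l-1}+\dots+F_l\circ\pi_i=0\quad\text{on }\mathfrak m_{\mathbb C}.$$

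So $f$ takes finitely many values on each fibre of $\pi_i|_{\mathfrak m_{\mathbb C}}$. The fibres are affine subspaces, so $f$ is constant on them. Hence $f=f_i\circ\pi_i$ for a polynomial $f_i$ on $(\mathfrak g_i\ominus\mathfrak h_i)_{\mathbb C}$. The same equation shows that $f_i\in S(\mathfrak g_i,\mathfrak h_i)$. ∎

It remains to find the elements of degrees one and two when $\mathfrak g$ is simple.

**Theorem 5.** *Let $\mathfrak g$ be simple. Every GO form has the shape (2). Every nonzero real linear form in $S$ is a multiple of $\ell_{\mathfrak s}$ for a block $\mathfrak s$ in rows 1–4.*

**Proof of Theorem A, given Theorem 5.** One direction is Lemma 2.

For the other, Proposition 1 and Theorem 4 express a GO form as a sum of real quadratic elements of the algebras $\pi_i^*S(\mathfrak g_i,\mathfrak h_i)$ and of products of two real linear elements of these algebras. For $i=0$ these elements are polynomials in $p_0$. For $i\ge1$ they are given by Theorem 5. Finally, the simple ideals of $\mathfrak h_i$ are exactly the simple ideals of $\mathfrak h$ contained in $\mathfrak g_i$. ∎

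## 4. Simple groups: finding a large ideal

In §§4–5, $\mathfrak g$ is simple and $\mathfrak h\ne\mathfrak g$. For a simple subalgebra $\mathfrak s$, let $\mathfrak c$ be its centralizer, and put

$$\mathfrak n=\mathfrak s\oplus\mathfrak c,\qquad \mathfrak v=\mathfrak n^\perp.$$

Call $\mathfrak s$ *large* if $(\mathfrak g,\mathfrak s)$ is isomorphic to one of the following standard pairs.

**Type I.**

- $\mathfrak{su}(k)\subset\mathfrak{su}(k+r)$, with $1\le r\le k$ and $k\ge2$.
- $\mathfrak{sp}(k)\subset\mathfrak{sp}(k+r)$, with $1\le r\le k$ or $(k,r)=(1,2)$.
- $\mathfrak{so}(k)\subset\mathfrak{so}(k+r)$, with $1\le r\le k-2$ and $k+r\ge7$.
- $\mathfrak{sp}(k)\subset\mathfrak{su}(2k)$ with $k\ge2$, and $\mathfrak{su}(k)\subset\mathfrak{so}(2k)$ with $k\ge5$.
- $\mathsf G_2\subset\mathfrak{so}(7)$; $\ \mathfrak{su}(3)\subset\mathsf G_2$; $\ \mathfrak{so}(9)\subset\mathfrak f_4$; $\ \mathfrak f_4,\mathfrak{so}(10),\mathfrak{su}(6)\subset\mathfrak e_6$; $\ \mathfrak e_6,\mathfrak{so}(12)\subset\mathfrak e_7$; $\ \mathfrak e_7\subset\mathfrak e_8$.

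**Type II.** Rows 4, 6, 7, 8 and 9 of Table 1.

**Type III.** $\mathfrak{so}(8)\subset\mathfrak f_4$, $\ \mathfrak{so}(7)\subset\mathfrak f_4$ and $\mathfrak{so}(9)\subset\mathfrak e_6$.

In type I, the pair $(\mathfrak g,\mathfrak n)$ is symmetric or belongs to one of the spheres $\mathrm{Spin}(7)/G_2$ and $G_2/\mathrm{SU}(3)$. So $\mathfrak v$ is an irreducible $\mathfrak n$-module.

Let $\kappa$ denote the negative Killing form. Let $\mathfrak h^{\rm ess}$ be the ideal of $\mathfrak h$ generated by the stabilizer of a generic point of $\mathfrak m$. Losev lists all subalgebras that occur as $\mathfrak h^{\rm ess}$ [L1, Theorem 1.3 and Proposition 2.6]. He also lists the simple subalgebras of small index [L1, Proposition 3.5]. We use the following facts, which are read off from his tables and stated for compact forms.

- **(F1)** If $\mathfrak s\subsetneq\mathfrak g$ is simple and $\kappa_{\mathfrak g}|_{\mathfrak s}<2\kappa_{\mathfrak s}$, then $\mathfrak s$ is large.
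- **(F2)** If $\mathfrak h^{\rm ess}\ne0$, then $\mathfrak h^{\rm ess}$ has a large simple ideal.
- **(F3)** If $\mathfrak s$ is large, then $\mathfrak n^{\rm ess}\subset\mathfrak s$, except possibly for $\mathfrak{su}(k)\subset\mathfrak{su}(k+r)$, for $\mathfrak{sp}(k)\subset\mathfrak{sp}(k+r)$ and for rows 2–4 of Table 1. In all other cases, no nonzero ideal of $\mathfrak n$ other than $\mathfrak s$ appears in Losev's list.

The next lemma follows the index method of Andreev, Vinberg and Elashvili [AVE]. The slice $\mathbb C^2\oplus\mathbb C^2$ that it produces also plays a role in Losev's computation of Weyl groups [L3].

**Lemma 6.** *Suppose that $H$ has finite generic stabilizer on $\mathfrak m$. Let $\Sigma\subset\mathfrak m_{\mathbb C}$ be the closed set of points with infinite stabilizer in $H_{\mathbb C}$. If $\Sigma$ has codimension one, then $\mathfrak h$ has a large simple ideal.*

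*Proof.* We use Luna's slice theorem [Lu]. Partition $\mathfrak m_{\mathbb C}$ according to the conjugacy class of the stabilizer of the closed orbit in each orbit closure. There are finitely many pieces, and they are locally closed. So one piece contains a dense open subset of a hypersurface $D\subset\Sigma$.

Take a point of this open subset and a point $v$ of the corresponding closed orbit. Let $L$ be the stabilizer of $v$, which is reductive. Write the slice module as

$$N=\mathfrak m_{\mathbb C}/[\mathfrak h_{\mathbb C},v]=N^L\oplus N'.$$

A saturated neighbourhood of $v$ is modelled, in the étale topology and with the same stabilizers, on $H_{\mathbb C}\times_LN$. Our piece corresponds to $H_{\mathbb C}\times_L(N^L\times\mathcal N)$, where $\mathcal N$ is the null cone of $N'$. It follows that:

- $L$ is infinite and has finite generic stabilizer on $N'$;
- $\mathcal N$ contains a hypersurface of $N'$ whose points have infinite stabilizer.

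After conjugation, a maximal compact subgroup $K$ of $L$ lies in $H$. As $L$-modules,

$$\mathfrak m_{\mathbb C}\oplus\mathfrak l\cong N\oplus\mathfrak h_{\mathbb C}.\tag{3}$$

The modules $\mathfrak m_{\mathbb C}$, $\mathfrak l$ and $\mathfrak h_{\mathbb C}$ are complexifications of real $K$-modules. Hence $N'=E\otimes\mathbb C$ for a Euclidean $K$-module $E$. The null cone lies in the quadric defined by the Euclidean form.

If $\dim E\le1$, then $L^\circ$ acts trivially on $N'$. If $\dim E=2$, then $L^\circ$ acts through $\mathrm{SO}(2,\mathbb C)$ with finite kernel, so only the origin has infinite stabilizer. Both cases contradict the two properties above.

So $\dim E\ge3$. The quadric is then irreducible and must equal $\mathcal N$. Every homogeneous $L^\circ$-invariant of positive degree vanishes on $\mathcal N$, so it is divisible by the Euclidean form. That form therefore generates the invariants.

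Consequently $K^\circ$ is transitive on the unit sphere of $E$, with finite stabilizers. The sphere is simply connected, so it is diffeomorphic to $K^\circ$. Hence $K^\circ=\mathrm{SU}(2)$ and $N'=\mathbb C^2\oplus\mathbb C^2$.

For $X=\operatorname{diag}(i,-i)\in\mathfrak{su}(2)$, the trace of $-X^2$ is $4$ on $N$ and $8$ on $\mathfrak l$. By (3),

$$\kappa_{\mathfrak g}(X,X)=2\kappa_{\mathfrak h}(X,X)-4.$$

The invariant form $\kappa_{\mathfrak g}-2\kappa_{\mathfrak h}$ on $\mathfrak h$ is positive on the centre. It must therefore be negative on some simple ideal. Apply (F1). ∎

**Proposition 7.** *If some GO form is not a multiple of $\lVert p\rVert^2$, then $\mathfrak h$ has a large simple ideal.*

*Proof.* Suppose there is no large simple ideal. By (F2) the generic stabilizer is finite. By Lemma 6, $\Sigma$ has codimension at least two.

Let $q$ be a GO form. Adding a multiple of $\lVert p\rVert^2$, we may assume that $q>0$.

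For $p\notin\Sigma$, the map $Z\mapsto[p,Z]$ is injective on $\mathfrak h_{\mathbb C}$. Solvability of (1) at such $p$ is expressed by the vanishing of minors. These vanish at real points, and hence everywhere. By Cramer's rule, the unique solution $Z(p)$ is regular outside $\Sigma$.

Since $\operatorname{codim}\Sigma\ge2$, it extends to a polynomial map. By uniqueness this map is real, equivariant and homogeneous of degree one, so it is linear. Lemma 3 shows that $q$ is a multiple of $\lVert p\rVert^2$. ∎

## 5. Simple groups: proof of Theorem 5

We first record a fact about quaternionic matrices.

**Lemma 8.** *Let $r\ge2$, and let $y\in\mathfrak{sp}(r)$ have quaternionic rank at least two. Then some conjugate of $y$ is orthogonal to every diagonal element of $\mathfrak{sp}(r)$ that commutes with it.*

*Proof.* Let $r=2$. Then $y$ is conjugate to $\operatorname{diag}(a\mathbf i,b\mathbf j)$ with $a,b>0$. Rotating by $\pi/4$ gives

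$$\begin{pmatrix}\alpha&\beta\\ \beta&\alpha\end{pmatrix},\qquad \alpha=\tfrac12(a\mathbf i+b\mathbf j),\quad\beta=\tfrac12(a\mathbf i-b\mathbf j).$$

A diagonal element commuting with this matrix has the form $\operatorname{diag}(t_1\alpha,t_2\alpha)$, with $t_1,t_2$ real and $t_1\alpha\beta=t_2\beta\alpha$. The imaginary part of this equation gives $t_1=-t_2$, which is the required orthogonality. If $a\ne b$, the real part gives $t_1=t_2$, so the element is zero.

Let $r\ge3$. Conjugate $y$ to $\operatorname{diag}(a\mathbf i,b\mathbf i,-c\mathbf i,\dots)$ with $a\ge b>0$ and $c\ge0$, in a basis $\epsilon_1,\dots,\epsilon_r$. For small $\theta\ne0$, its compression to the span of $\epsilon_1$ and $\epsilon_2\cos\theta+\epsilon_3\sin\theta$ is $\operatorname{diag}(a\mathbf i,b'\mathbf i)$ with $0<b'<a$.

By the first paragraph, some conjugate of $y$ has an upper left $2\times2$ corner that commutes with no nonzero diagonal element. This property is the nonvanishing of a real analytic function on the connected group $\mathrm{Sp}(r)$. So is each condition $y_{1j}\ne0$ with $j>1$, and each of these can be achieved by permuting the basis. Hence one conjugate has all these properties.

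If $\operatorname{diag}(u_1,\dots,u_r)$ commutes with that conjugate, the corner forces $u_1=0$. Then $u_1y_{1j}=y_{1j}u_j$ forces every $u_j=0$. ∎

Now let $q$ be a GO form that is not a multiple of $\lVert p\rVert^2$. By Proposition 7, $\mathfrak h$ has a large simple ideal $\mathfrak s$. We pass to its normalizer $\mathfrak n$, a device also used in [CCYZ, §3]. We have

$$\mathfrak h=\mathfrak s\oplus(\mathfrak h\cap\mathfrak c),\qquad\mathfrak m=\mathfrak v\oplus\mathfrak w,\qquad\mathfrak w=\mathfrak c\ominus(\mathfrak h\cap\mathfrak c).$$

The subspace $\mathfrak w$ consists of the $\mathfrak s$-fixed vectors of $\mathfrak m$. So $A$ preserves both $\mathfrak v$ and $\mathfrak w$. For $x\in\mathfrak v$, condition (1) gives $[x,Ax]\in\mathfrak v$. Thus $q|_{\mathfrak v}$ is $\mathfrak n$-invariant.

### Step 1. On $\mathfrak v$, the form $q$ agrees with a form (2)

*Type I.* The module $\mathfrak v$ is irreducible, so $A|_{\mathfrak v}$ is scalar.

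*Type II.* In row 9 every invariant form is allowed. In the other rows, $\mathfrak v$ is the sum of two inequivalent irreducible $\mathfrak n$-modules:

| row | first summand | second summand |
|---|---|---|
| 4 | $\mathfrak{su}(2k)\ominus\mathfrak{sp}(k)$ | $\mathbb C^{2k}$ |
| 6 | $\Lambda^2\mathbb C^k$ | $\mathbb C^k$ |
| 7 | $\mathbb R^7$ | $\mathbb R^8\otimes\mathbb R^r$ |
| 8 | $\mathbb R^7$ | $\mathbb R^7\otimes\mathbb R^2$ |

The form $e_{\mathfrak s}$ is the squared norm on the first summand and zero on the second. Together with $\lVert p\rVert^2$ it spans the invariant forms on $\mathfrak v$.

*Type III.* We show that $A|_{\mathfrak v}$ is scalar.

For $\mathfrak{so}(8)\subset\mathfrak f_4$, the space $\mathfrak v$ is the sum of three inequivalent 8-dimensional modules $\mathfrak v_j$, and the bracket of any two is the third. The operator $A$ acts on $\mathfrak v_j$ by a scalar $a_j$. For $x\in\mathfrak v_1$ and $y\in\mathfrak v_2$, the $\mathfrak v_3$-component of (1) at $x+y$ is $(a_2-a_1)[x,y]=0$. So $a_1=a_2$, and likewise $a_2=a_3$.

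In the other two cases there is an intermediate subalgebra $\mathfrak u$:

$$\mathfrak n=\mathfrak{so}(7)\oplus\mathfrak{so}(2)\subset\mathfrak u=\mathfrak{so}(9)\subset\mathfrak f_4,$$

$$\mathfrak n=\mathfrak{so}(9)\oplus\mathbb R\subset\mathfrak u=\mathfrak{so}(10)\oplus\mathbb R\subset\mathfrak e_6.$$

The irreducible summands of $\mathfrak v$ are $\mathfrak u^\perp$ and $\mathfrak u\ominus\mathfrak n$. Their dimensions are $16,14$ in the first case and $32,9$ in the second.

Suppose that $A$ has distinct eigenvalues $a,a'$ on them. For $x\in\mathfrak u^\perp$ and $y\in\mathfrak u\ominus\mathfrak n$, the $\mathfrak u^\perp$-component of (1) at $x+y$ is $[x,(a'-a)y+Z]=0$. Thus $\mathfrak u=\mathfrak n+\mathfrak u_x$, where $\mathfrak u_x$ is the stabilizer of $x$. So this stabilizer is transitive on the compact homogeneous space of the pair $(\mathfrak u,\mathfrak n)$.

This is impossible for generic $x$. In the first case $\mathfrak u_x=\mathfrak{spin}(7)$ fixes a vector of $\mathbb R^9$, so it is not transitive on 2-planes. In the second case $\mathfrak u_x=\mathfrak{su}(4)\oplus\mathbb R$, which has no transitive action on $S^9$. This completes Step 1.

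By Lemma 2 we may subtract the form found in Step 1. From now on $A|_{\mathfrak v}=0$.

### Step 2. GO forms that vanish on $\mathfrak v$

We claim that such a form is a multiple of $\ell_{\mathfrak s}^2$ in rows 1–4, a multiple of $e_{\mathfrak s}$ in row 5, and zero in all other cases.

For $x\in\mathfrak v$, let $\mathfrak f_x$ be the projection to $\mathfrak c$ of the stabilizer $\mathfrak n_x$. For $y\in\mathfrak w$, condition (1) at $x+y$ splits into $[x,Ay+Z]=0$ and $[y,Ay+Z]=0$. Let $u$ be the $\mathfrak c$-component of $Ay+Z$. Then

$$u\in\mathfrak f_x,\qquad[u,y]=0,\qquad\langle u,y'\rangle=\langle Ay,y'\rangle\ \text{ for all }y'\in\mathfrak w.\tag{4}$$

Moving $x$ by $\exp\mathfrak c$ replaces $\mathfrak f_x$ by any of its conjugates in $\mathfrak c$.

If $\mathfrak n^{\rm ess}\subset\mathfrak s$, then $\mathfrak f_x=0$ for generic $x$, and (4) gives $A=0$. In rows 2–4 we have $\mathfrak c=\mathbb R\zeta_{\mathfrak s}$, so the claim is immediate. By (F3), two families remain.

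**The pairs $\mathfrak{su}(k)\subset\mathfrak{su}(k+r)$ with $r\le k$.** Here $\mathfrak c\cong\mathfrak u(r)$, and $\mathfrak v$ consists of the complex $k\times r$ matrices. A pair $(X,Y)\in\mathfrak n$ fixes $x$ when $Xx=xY$, and then $Y$ commutes with $x^*x$.

Choose $x$ so that $x^*x$ is diagonal with distinct positive entries. Then $\mathfrak f_x$ consists of diagonal matrices. If $r=k$, these matrices are also traceless, because $\operatorname{tr}X=\operatorname{tr}Y$ and $\operatorname{tr}X+\operatorname{tr}Y=0$.

Every element of $\mathfrak u(r)$ is conjugate to one with constant diagonal: diagonalize it and conjugate by the Fourier matrix. So $y'\in\mathfrak w$ is orthogonal to some conjugate of $\mathfrak f_x$ whenever $y'$ is traceless, and always when $r=k$. By (4) and the symmetry of $A$, every such $y'$ lies in $\ker A$.

Thus $q=0$ if $r=k$. If $r<k$, then $\ker A$ contains $\mathfrak m\cap\ker\ell_{\mathfrak s}$, so $q$ is a multiple of $\ell_{\mathfrak s}^2$.

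**The pairs $\mathfrak{sp}(k)\subset\mathfrak{sp}(k+r)$.** Here $\mathfrak c=\mathfrak{sp}(r)$, and we may assume that $\mathfrak w\neq0$.

Let $r=1$. If $\mathfrak h\cap\mathfrak c=0$, then (4) gives $[Ay,y]=0$ on $\mathfrak{sp}(1)$, so $A|_{\mathfrak w}$ is scalar. Otherwise $\mathfrak w$ is an irreducible plane, and $A|_{\mathfrak w}$ is again scalar. In both cases $q$ is a multiple of $e_{\mathfrak s}$.

Let $r\ge2$. Since $r\le k+1$, we can choose $x$ with $x^*x$ diagonal with distinct entries. As before, $\mathfrak f_x$ then consists of diagonal matrices. Lemma 8 and (4) give $q(y)=0$ for every $y\in\mathfrak w$ of rank at least two.

The subalgebra generated by $\mathfrak w$ is normalized by $\mathfrak w$ and by $\mathfrak h\cap\mathfrak c$. It is therefore an ideal and equals $\mathfrak{sp}(r)$. The sum of two rank-one elements with different images has rank two. So if $\mathfrak w$ had no element of rank at least two, it would lie in a single $\mathfrak{sp}(1)$, which is impossible. Elements of rank at least two are thus dense in $\mathfrak w$, and $q=0$.

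This proves the claim and the first assertion of Theorem 5.

### Step 3. Linear forms

Let $\ell\in S$ be a nonzero real linear form. Then $\ell^2$ is a GO form of rank one. Since $\dim\mathfrak m\ge2$, Proposition 7 provides a large simple ideal $\mathfrak s$.

The form $\ell$ is $\mathfrak s$-invariant, so it vanishes on $\mathfrak v$, and Step 2 applies to $\ell^2$. In row 5 the restriction of $e_{\mathfrak s}$ to $\mathfrak m$ has rank $0$, $2$ or $3$. Hence $\mathfrak s$ is a block in rows 1–4 and $\ell\in\mathbb R\ell_{\mathfrak s}$.

Theorem 5, and with it Theorem A, is proved. ∎

## 6. Proof of Theorem B

Let $q\ge0$ be as in (2), and let $\mathfrak k$ be the subalgebra generated by $\mathfrak h+\Delta$. We must show that $\mathfrak k=\mathfrak g$ if and only if (a)–(c) hold. Since $q\ge0$, a subalgebra $\mathfrak u\supset\mathfrak h$ contains $\mathfrak k$ exactly when $q$ vanishes on $\mathfrak u^\perp$.

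**Condition (a).** Let $i\geq1$ and $\pi_i(\mathfrak h)\ne\mathfrak g_i$, and first exclude row 9. Define a proper subalgebra $\mathfrak u_i\subset\mathfrak g_i$ containing $\pi_i(\mathfrak h)$ as follows.

- If $\mathfrak g_i$ contains no block, take $\mathfrak u_i=\pi_i(\mathfrak h)$.
- In rows 1, 2, 3 and 5, take the normalizer of the block in $\mathfrak g_i$.
- In rows 4, 6, 7 and 8, take $\mathfrak u(2k)$, $\mathfrak{so}(2k)$, $\mathfrak{so}(8)\oplus\mathfrak{so}(r)$ and $\mathfrak{so}(7)\oplus\mathfrak{so}(2)$, respectively.

Two blocks lie in the same $\mathfrak g_i$ only for $\mathfrak{sp}(1)\oplus\mathfrak{sp}(1)\subset\mathfrak{sp}(2)$, and then they have the same normalizer.

By (2), $A$ acts as $c_i$ on $\mathfrak g_i\ominus\mathfrak u_i\subset\mathfrak m$. If $c_i=0$, then $\pi_i(\mathfrak k)\subset\mathfrak u_i$ and $\mathfrak k\ne\mathfrak g$. If $c_i>0$, then $\Delta$ contains $\mathfrak g_i\ominus\mathfrak u_i$. The subalgebra generated by this subspace is a nonzero ideal of $\mathfrak g_i$, so $\mathfrak g_i\subset\mathfrak k$.

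In row 9 the block has zero centralizer in $\mathfrak g_i$. So $(\mathfrak g_i,\mathfrak s)$ is a direct summand of $(\mathfrak g,\mathfrak h)$, and $A$ preserves $\mathfrak g_i\ominus\mathfrak s$. The subalgebras strictly between $\mathsf G_2$ and $\mathfrak{so}(8)$ are copies of $\mathfrak{so}(7)$. So here too, (a) implies $\mathfrak g_i\subset\mathfrak k$, and its failure implies $\mathfrak k\neq\mathfrak g$.

**Condition (b).** The hypothesis of (b) says that $\pi_i(\mathfrak h)=\mathfrak g_i$ and $\pi_j=\theta\pi_i$ on $\mathfrak h$ for an isomorphism $\theta:\mathfrak g_i\to\mathfrak g_j$. Neither ideal then contains a block.

The proper subalgebra $\{X:X_j=\theta X_i\}$ contains $\mathfrak h$. On its orthogonal complement,

$$q(x-\theta x)=(c_i+c_j)\lVert x\rVert^2,\qquad x\in\mathfrak g_i.$$

So (b) says exactly that $\mathfrak k$ lies in no such subalgebra.

**Condition (c).** If $q(z)=0$ for some nonzero $z\in\mathfrak m\cap\mathfrak g_0$, then $\mathfrak k$ lies in the proper ideal $z^\perp$.

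Thus all three conditions are necessary.

**Sufficiency.** Assume (a)–(c). By (a), $\mathfrak k$ contains every simple ideal onto which $\mathfrak h$ does not project. In particular, $\mathfrak k$ projects onto every simple ideal.

By Goursat's lemma, the projection of $\mathfrak k$ to a sum of two simple ideals is either everything or the graph of an isomorphism. Conditions (a) and (b) exclude graphs. A subalgebra of a semisimple Lie algebra that projects onto each simple ideal and each pair of simple ideals is the whole algebra. Hence $\mathfrak k$ projects onto $[\mathfrak g,\mathfrak g]$, and

$$\mathfrak k\supset[\mathfrak k,\mathfrak k]=[\mathfrak g,\mathfrak g].$$

So $\mathfrak k^\perp\subset\mathfrak m\cap\mathfrak g_0$. Since $q$ vanishes on $\mathfrak k^\perp$, condition (c) gives $\mathfrak k=\mathfrak g$. ∎

## 7. Proof of Corollary C

**Part 1.** Without blocks, (2) is the restriction of an invariant form $\langle Cp,p\rangle$ on $\mathfrak g$. Since $[p,Cp]=0$, condition (1) holds with $Z(p)=(Cp)_{\mathfrak h}$. This map is linear and equivariant, so Lemma 3 applies.

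**Part 2.** The vectors $\zeta_{\mathfrak s}$ commute with each other and with $\mathfrak h$. They span the Lie algebra $\mathfrak z$ of a torus $T$, and $q$ is $\operatorname{Ad}(T)$-invariant. So $G\times T$ acts isometrically by $(g,t)\cdot xH=gxt^{-1}H$.

For this action the cotangent space at the origin is $\{(p,-p_{\mathfrak z}):p\in\mathfrak m\}\subset\mathfrak g\oplus\mathfrak z$. Each $\ell_{\mathfrak s}$ becomes a linear function of the second, central, component. Hence $q$ is the restriction of an invariant form on $\mathfrak g\oplus\mathfrak z$, and the argument of part 1 applies.

**Part 3.** Let $K$ be the simple group. By Ochiai and Takahashi [OT], the identity component of the isometry group consists of products of left and right translations. It is therefore the image of $G=K\times L$ for a closed connected subgroup $L\subset K$, with isotropy group $H=\operatorname{diag}L$.

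The algebra $\mathfrak h$ meets every simple ideal of $\mathfrak g$ trivially, so there is no block. By part 1, a GO metric is naturally reductive. Conversely, every naturally reductive metric is GO. ∎
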